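\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{The maximal function of a $\BV$ function\\ in an arbitrary normed space
\footnote{{\bf 2020 Mathematics Subject Classification}: 42B25, 26B30, 30L99, 52A20.
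\hfill\break {\it Keywords\,}: function of bounded variation, centered maximal function,
$W^{1,1}$-problem, convex body, metric measure space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the centered Hardy--Littlewood maximal operator of any $n$-dimensional
normed space increases the total variation by at most a factor depending only on $n$.
The same is true of the local maximal operator of any open set, and absolute
continuity of the variation measure is preserved. No smoothness is assumed of the
unit ball or of the open set. Examples show that the result fails for arbitrarily
small nonconvex Lipschitz perturbations of a square, and in some doubling metric spaces
that support a Poincar\'e inequality.
\end{abstract}

\section{Introduction}

A basic question about functions of bounded variation ($\BV$ functions) is which
nonlinear operations keep the total variation under control. For products, Lahti
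\cite{L1} proved that
\[
\Vert D(uv)\Vert(\Om)\le \int_{\Om}|u|^{\vee}\,d\Vert Dv\Vert
+\int_{\Om}|v|^{\vee}\,d\Vert Du\Vert ,
\]
where $^{\vee}$ denotes the upper approximate limit. This holds for all
$u,v\in L^1_{\loc}(\Om)$ and all open sets $\Om$, in every complete metric space $X$
with a doubling measure and a Poincar\'e inequality. Another operation that makes
sense in any such space is the centered maximal operator: $M_{\Om}u(x)$ is the supremum of
the averages of $|u|$ over the balls with center $x$ and radius
$r<\dist(x,X\setminus\Om)$. Its effect on the total variation is much harder to control.

In Euclidean spaces, $M_\Om$ is bounded on $W^{1,p}(\Om)$ for $p>1$, see \cite{Ki,KL}.
Haj{\l}asz and Onninen \cite{HO} asked whether the gradient bound survives at $p=1$.
This is known as the $W^{1,1}$-problem. Kurka \cite{Ku} solved it on the real line.
For results on non-centered operators see e.g. \cite{APL,Lu3,We}, and for fine
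properties obtained under the assumption that the maximal function is locally $\BV$,
see \cite{L2,LW}.

The centered problem in higher dimensions was settled only recently. The bound for
disks in the plane was proved in \cite{OA}. The work closest to ours is that of Long
\cite{Lo}, who proved the bound on $\R^n$, $n\ge2$, for averages over each fixed convex
body of class $C^{1,\theta}$, $\theta>0$, and who also treats certain probability kernels.
For those bodies, the H\"older continuity of the normal is what makes an error term
summable, and a bound that is uniform over convex bodies is expressly not claimed.

From the metric point of view, one would like to know whether the bound really depends on the
smoothness of balls, or only on the triangle inequality. We show that in a vector space
the triangle inequality is enough.

\begin{theorem}\label{thm:intro}
Let $X$ be an $n$-dimensional normed space with Lebesgue measure, let
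$\Om\subset X$ be open, and let $u\in L^1_{\loc}(\Om)$ with $\Vert Du\Vert(\Om)<\infty$.
Then $M_{\Om}u\in L^1_{\loc}(\Om)$ and
\[
\Vert DM_{\Om}u\Vert(\Om)\le C\Vert Du\Vert(\Om).
\]
The singular parts satisfy $\Vert DM_{\Om}u\Vert^s\le C\Vert Du\Vert^s$ as measures on
$\Om$. The constant $C$ depends only on $n$.
\end{theorem}

In particular, if $u\in W^{1,1}(\Om)$, then $M_\Om u\in W^{1,1}_{\loc}(\Om)$ and
$\Vert\nabla M_\Om u\Vert_{L^1(\Om)}\le C\Vert\nabla u\Vert_{L^1(\Om)}$, with gradients
measured in the dual norm. Cubes, polytopes and all other symmetric convex bodies are
covered with one constant. Nonsymmetric bodies are included in Theorem \ref{thm:main}.
The estimate up to the boundary of an arbitrary open set is the endpoint case of \cite{KL},
and as far as we know it is new even for the Euclidean norm.

The hypotheses cannot be relaxed in the two most obvious ways. In
Example \ref{ex:nonconvex} the bound fails for a star-shaped set that is arbitrarily close to a
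square in the Lipschitz sense. In Example \ref{ex:PI} it fails in a metric space that is
bi-Lipschitz equivalent to the line.

The proof has three parts, and it does not use the results of \cite{Ku,Lo,OA}.
In Section \ref{sec:one} we consider radii in one dyadic interval. We show that if $\nabla f$
lies in a narrow cone up to an error in a \emph{negative} H\"older norm, then the gradient of
the maximal function lies in a wider cone up to a comparable error in $L^1$. Smoothness
of the ball is replaced by the fact that the balls with a given boundary point increase
as the center moves away from that point along a ray. In Section \ref{sec:sum} we follow the
direction of $\nabla f$ through the scales by a stopping time argument, and integrate by parts.
This construction is inspired by the $\eps$-approximation of harmonic functions due to
Varopoulos and Garnett, see \cite[Chapter VIII]{Ga}. In Section \ref{sec:proof} we treat the
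balls that come close to $\partial\Om$. Throughout, we differentiate the maximal function at
an optimal radius and use the stationarity of that radius, an idea that we take
from Luiro \cite{Lu1,Lu2,Lu3}.

\section{Preliminaries}\label{sec:prelim}

In a metric measure space, $\Vert Du\Vert(\Om)$ is defined by relaxing the integral of the
upper gradient along locally Lipschitz functions that converge to $u$ in $L^1_{\loc}(\Om)$,
see \cite{Mi,L1}. In Euclidean space this is the usual total variation \cite{AFP}.
A bi-Lipschitz change of metric changes it by a bounded factor. By John's theorem, every
$n$-dimensional normed space is isometric to $\R^n$ with a norm whose unit ball lies between
the Euclidean balls $B(0,1)$ and $B(0,\sqrt n)$. So from now on we work in $\R^n$, and
$|\cdot|$, $B(x,r)$, $\dist$ and $\Vert Du\Vert$ are Euclidean. For a set $W$, we denote by $|W|$ its
Lebesgue measure and by $W^b$ its open $b$-neighborhood.

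\begin{proposition}[{\cite[Proposition 4.1]{L1}}]\label{prop:lsc}
Suppose that $u_i\in L^1_{\loc}(\Om)$ converge a.e. to an a.e. finite function $u$, and that
$\liminf_i\Vert Du_i\Vert(\Om)<\infty$. Then $u\in L^1_{\loc}(\Om)$ and
$\Vert Du\Vert(\Om)\le\liminf_i\Vert Du_i\Vert(\Om)$.
\end{proposition}

Let $L\ge1$ be an integer and let $K$ be an open convex set with
\begin{equation}\label{eq:K}
B(0,1)\subset K\subset B(0,L).
\end{equation}
Constants $C$ depend only on $n$ and $L$. The gauge $N(y):=\inf\{s>0:\,y\in sK\}$ is convex,
positively homogeneous and $1$-Lipschitz, and $|y|/L\le N(y)\le|y|$. Set
\[
A_rf(x):=\frac1{|rK|}\int_{x+rK}f\,dy,\qquad
d(x):=\inf_{z\notin\Om}N(z-x),\qquad
M_\Om u(x):=\sup_{0<r<d(x)}A_r|u|(x).
\]
For smooth $f$ we have
\begin{equation}\label{eq:derivatives}
\nabla A_rf(x)=\frac1{|rK|}\int_{x+rK}\nabla f\,dy,\qquad
\partial_rA_rf(x)=\frac1{r|rK|}\int_{x+rK}(y-x)\cdot\nabla f\,dy .
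\end{equation}
In the polar coordinates $x=z-s\theta$, with $s>0$ and $\theta\in\partial K$, Lebesgue measure is the
product of $s^{n-1}ds$ and a measure on $\partial K$ of mass $n|K|$.

\emph{Until the proof of Theorem \ref{thm:main} we assume that $N$ is smooth outside the origin.
No constant will depend on this assumption.}

For $y\ne0$ we have $\nabla N(y)\cdot y=N(y)$, and $\nabla N(y)$ belongs to
\[
K^\circ:=\{q:\,q\cdot\xi\le N(\xi)\text{ for all }\xi\in\R^n\}\subset\overline B(0,1).
\]
Let $\omega_\delta(w)$ be the diameter of the set $\nabla N(B(w,\delta)\setminus\{0\})$.

\begin{lemma}\label{lem:convex}
For all $\delta,R>0$, $w\ne0$ and $q\in K^\circ$,
\[
\int_{B(0,R)}\omega_\delta\,dy\le CR^{n-1}\delta
\qquad\text{and}\qquad
|q-\nabla N(w)|\le\frac{N(w)-q\cdot w}{\delta}+\omega_\delta(w).
\]
\end{lemma}
\begin{proof}
For the first claim we can assume that $\delta\le R$. The gradient of a convex function $g$ on $B(y,\delta)$ is bounded by
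$C\delta^{-n-1}\int_{B(y,2\delta)}|g|$, see \cite[Section 6.3]{EG}. Apply this to $N$ minus a
suitable affine function, and use the Poincar\'e inequality twice. Since the Hessian of $N$ is a
positive semidefinite measure, we get $\omega_\delta(y)\le C\delta^{1-n}\Delta N(B(y,2\delta))$.
Now integrate, noting that $\Delta N(B(0,3R))\le CR^{n-1}$ because $|\nabla N|\le1$.

For $|\xi|=\delta$ we have
$q\cdot(w+\xi)\le N(w+\xi)\le N(w)+\nabla N(w)\cdot\xi+\delta\omega_\delta(w)$.
Taking $\xi$ in the direction of $q-\nabla N(w)$ gives the second claim.
\end{proof}

\begin{lemma}\label{lem:identity}
Let $f$ be smooth, $p\in\R^n$ and $r>0$. Let $\psi=\Psi\circ N$, where $\Psi$ is a bounded Borel
function with compact support in $(0,\infty)$. Then
\[
\int\psi\Big(\nabla f-\frac pr\,(y\cdot\nabla f)\Big)dy
=\int\psi\,(\nabla N-p)\frac{y\cdot\nabla f}{N}\,dy+\int\Xi\,\nabla f\,dy,
\]
where $\Xi$ is the matrix field
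\[
\Xi(y):=\psi(y)\Big(\frac1{N(y)}-\frac1r\Big)p\otimes y
+(n-1)\Big(\int_{N(y)}^\infty\Psi(s)\frac{ds}s\Big)\mathrm{Id}.
\]
\end{lemma}
\begin{proof}
By approximation we can assume that $\Psi$ is smooth. For $\xi\in\R^n$, the field
$\xi-(\xi\cdot\nabla N)y/N$ is orthogonal to $\nabla N$ and has divergence
$-(n-1)\xi\cdot\nabla N/N$. So its product with $\psi$ has the same divergence as
$(n-1)\xi\int_N^\infty\Psi(s)\,ds/s$. Integrating both fields against $\nabla f$ gives the claim
for $p=0$. The terms containing $p$ are the same on both sides.
\end{proof}

Finally, we fix some notation. Let
\[
\gamma:=1/40,\qquad \kappa:=2\gamma,\qquad \eps_0:=1/(100L),\qquad t_j:=2^{-j},
\]
and let $[\psi]_\gamma$ be the $\gamma$-H\"older seminorm of $\psi$. Let $\cQ_k$ be the family of closed dyadic
cubes of side $2^{-k}$. For a cube $Q$, let $Q^*$ be the concentric open cube with $12L$ times the side length.
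For each unit vector $e$, choose a basis of unit vectors $\xi_1,\dots,\xi_n$ such that the cone
$\cC_e:=\{v:\,\xi_i\cdot v\ge0\text{ for all }i\}$ has $e$ in its interior, and
\[
|v-(e\cdot v)e|\le\eps_0\,e\cdot v\qquad\text{for all }v\in\cC_e .
\]
We make these choices congruent to each other, and fix $0<\eps<1/10$, depending only on $n$ and $L$,
such that $\overline B(e,10\eps)\subset\cC_e$.

\section{The maximal function at one scale}\label{sec:one}

The goal of this section is the following estimate. It is essential that the size of $\nabla f$
does not appear on the right-hand side.

\begin{proposition}\label{prop:one}
Let $Q=[0,1]^n$, $f\in C_c^\infty(\R^n)$, $|e|=1$ and $\lambda>0$. Suppose that
\[
\dist\Big(\int\psi\,\nabla f\,dy,\ \cC_e\Big)\le\lambda[\psi]_\gamma
\qquad\text{for all nonnegative }\psi\in\Lip_c(Q^*).
\]
Then $h:=\max_{1\le r\le2}A_rf$ satisfies
\[
\int_Q(|\nabla h|-2e\cdot\nabla h)_+\,dx\le C\lambda .
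\]
\end{proposition}

We begin with the geometric part. It says that for most centers $x$, if a ball has
bounded mass and its boundary passes near a given point $z$, then the mass near
the boundary sits where the normal is almost the same as at $z$.

\begin{lemma}\label{lem:rays}
Let $z\in\R^n$, $0<\tau<1/4$ and $\Lambda>0$. Let $\phi\colon\R\to[0,1]$ be nondecreasing and
left-continuous, with $\phi=0$ on $(-\infty,0]$. Let $\nu_x$ be finite Borel measures that depend,
measurably, only on the direction of $z-x$. Let $E(x,z)$ be the supremum of
\[
\int_{\{y:\,N(y-x)>N(z-x)-\tau\}}\phi(s-N(y-x))\,|\nabla N(y-x)-\nabla N(z-x)|\,d\nu_x(y)
\]
over all $s$ such that $|s-N(z-x)|\le\tau$ and $\int\phi(s-N(y-x))\,d\nu_x(y)\le\Lambda$,
with $\sup\emptyset:=0$. Then
\[
\int_{\{x:\,1/2\le N(z-x)\le3\}}E(x,z)\,dx\le C\Lambda\sqrt\tau .
\]
\end{lemma}
\begin{proof}
By left-continuity it suffices to use rational values of $s-N(z-x)$, so $E$ is measurable.
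Fix $\theta\in\partial K$. Let $x_\rho:=z-\rho\theta$ for $1/2\le\rho\le3$, and write $\nu$ for $\nu_{x_\rho}$.
The function $\rho\mapsto N(y-x_\rho)-\rho$ is nonincreasing. Its derivative is $-\mathcal D_\rho(y)$, where
\[
\mathcal D_\rho(y):=1-\nabla N(y-x_\rho)\cdot\theta\ge0 .
\]
Let $g_\rho(y):=\max\{N(y-x_\rho)-\rho,-\tau\}$ and $\Theta(\alpha):=\int_0^\alpha\phi$, and define
\[
F(\rho,o):=\int\Theta(o-g_\rho)\,d\nu-2\Lambda o,\qquad
\Phi(\rho):=\min_{|o|\le\tau}F(\rho,o).
\]
Then $\Phi$ is nondecreasing. Also $|\Phi|\le2\Lambda\tau$, since $\Theta\ge0$ and $F(\rho,-\tau)=2\Lambda\tau$.

Suppose that $\Phi'(\rho)$ exists, and let $s=\rho+o$ be admissible in the definition of $E(x_\rho,z)$.
Then $\int\phi(o-g_\rho)\,d\nu\le\Lambda$, so $F(\rho,\cdot)$ is strictly decreasing on $[-\tau,o]$.
Thus its minimum is attained at some $o^*\ge o$. For $\rho'<\rho$, the convexity of $\Theta$ gives
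\[
\Phi(\rho)-\Phi(\rho')\ge F(\rho,o^*)-F(\rho',o^*)\ge F(\rho,o)-F(\rho',o).
\]
Dividing by $\rho-\rho'$ and using Fatou's lemma, we get
\[
\Phi'(\rho)\ge\int_{\{g_\rho>-\tau\}}\phi(s-N(y-x_\rho))\,\mathcal D_\rho(y)\,d\nu(y).
\]
By Lemma \ref{lem:convex} with $w=\rho\theta$ and $q=\nabla N(y-x_\rho)$, it follows that
$E(x_\rho,z)\le3\Phi'(\rho)/\delta+\Lambda\omega_\delta(z-x_\rho)$ for every $\delta>0$.
Integration in polar coordinates gives the bound $C\Lambda(\tau/\delta+\delta)$. Choose $\delta=\sqrt\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:one}]
We can assume that $\lambda=1$.

\medskip\noindent\textbf{Step 1: Decomposition of the gradient.}
Fix $i$ and let $T(\psi):=\int\psi\,\xi_i\cdot\nabla f\,dy$ on $\Lip_c(Q^*)$. Then
$T(\psi)\ge-[\psi]_\gamma$ for $\psi\ge0$. So the functional
\[
\psi\mapsto\inf\{T(\varphi)+[\psi-\varphi]_\gamma:\ 0\le\varphi\in\Lip_c(Q^*)\}
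\]
is finite and sublinear. By the Hahn--Banach theorem it dominates a linear functional $\beta_i$.
Then $|\beta_i(\psi)|\le[\psi]_\gamma$, and $T-\beta_i$ is positive and thus a Radon measure.
Doing this for every $i$, we write $\nabla f$ as the sum of a $\cC_e$-valued measure and an $\R^n$-valued
functional $\beta$ with $|\beta(\psi)|\le C[\psi]_\gamma$.

The integrand in the conclusion is convex in $\nabla h$. By weak lower semicontinuity it is therefore enough to treat
mollifications of $f$. Mollifying also the two terms, we can assume that
\[
\int\psi\,\nabla f\,dy=\int\psi\,G\,d\mu+\beta(\psi),\qquad |\beta(\psi)|\le C[\psi]_\gamma,
\qquad\psi\in\Lip_c(Q^{4L}),
\]
where $\mu$ is a finite, absolutely continuous positive measure and $|G-e|\le\eps_0$.
For vector or matrix valued test functions we apply $\beta$ componentwise.

Let $\Vert\psi\Vert_{j,y}$ be the essential supremum of $|\psi|+t_j|\nabla\psi|$ on $B(y,t_j)$.
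For each $j\ge1$ there is a measure $\sigma_j$ on $Q^{4L}$ such that
\begin{equation}\label{eq:sigma}
\sigma_j(\R^n)\le Ct_j^{-\gamma},\qquad
|\beta(\psi)|\le\int\Vert\psi\Vert_{j,y}\,d\sigma_j(y)\quad\text{for }\psi\in\Lip_c(Q^{3L}).
\end{equation}
To see this, take a finite partition of unity $(\vartheta_a)$ on $Q^{3L}$, consisting of $C/t_j$-Lipschitz
functions supported in balls $B(a,t_j/2)$ that meet $Q^{3L}$ and have bounded overlap. Give $a$ the mass
$\sup\{|\beta(\vartheta_a\psi)|:\,\Vert\psi\Vert_{j,a}\le1\}$. The second inequality is then clear.
If $\Vert\psi_a\Vert_{j,a}\le1$ for all $a$, then $\sum_a\pm\vartheta_a\psi_a$ is bounded by $C$ and is $C/t_j$-Lipschitz,
so its H\"older seminorm is at most $Ct_j^{-\gamma}$. Choosing the signs separately for each component of
$\beta$ gives the first inequality.

\medskip\noindent\textbf{Step 2: Exceptional centers.}
Let $J_0$ be a large integer, depending only on $n$ and $L$. For $j\ge J_0$, apply Lemma \ref{lem:rays}
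with $\tau=7t_j$ and $\Lambda=2t_j^{-2\kappa}$ four times. In the first three, $\phi=\chi_{(0,\infty)}$, and
$\nu_x$ is respectively $\sigma_j+\sigma_{j+1}$, $\mu$, and the restriction of $\mu$ to the half-space
\[
\Pi(x,z):=\{y:\,\nabla N(z-x)\cdot(y-z)\le-1/4\}.
\]
In the fourth, $\phi(\alpha)=\min\{1,\alpha_+/t_j\}$ and $\nu_x=\mu$. Let $E_j(x,z)$ be the sum of the four
resulting functions if $1/2\le N(z-x)\le3$, and zero otherwise. Let $Z_j$ be the set of $x\in Q$ for which
at least one of the numbers
\begin{gather*}
\sigma_j(\{z:\,E_j(x,z)>t_j^\kappa\}),\qquad
\int\omega_{2t_j}(y-x)\,d\sigma_j(y),\\
\sigma_j(\{y:\,\dist(N(y-x),\{1,2\})\le4t_j\})
\end{gather*}
exceeds $t_j^\kappa$. By Fubini's theorem and Lemmas \ref{lem:rays} and \ref{lem:convex}, the integral of
each of these over $x\in Q$ is at most $Ct_j^{1/2-3\kappa-\gamma}$. Hence $|Z_j|\le Ct_j^{1/4}$.
Let $J(x)$ be the least $J\ge J_0$ such that $x\notin Z_j$ for all $j\ge J$. Then
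$\int_Q2^{\gamma J(x)}\,dx\le C$.

Fix $x\in Q$ such that $J:=J(x)<\infty$ and $h$ is differentiable at $x$. Translate all the objects so that $x=0$.
Take $r\in[1,2]$ with $h(0)=A_rf(0)$. Since $A_rf$ touches $h$ from below,
$\nabla h(0)=V/|rK|$, where $V:=\int_{rK}\nabla f\,dy$. It is enough to show that
\begin{equation}\label{eq:goal}
|V|-2e\cdot V\le Ct_J^{-\gamma}.
\end{equation}
All indices below are at least $J$.

\medskip\noindent\textbf{Step 3: Profiles and active scales.}
For a function $\eta$ and $|p|\le1$, write
\begin{gather*}
m(\eta):=\int\eta\,d\mu,\qquad V(\eta):=\int\eta\,\nabla f\,dy,\qquad
R(\eta):=\int\eta\,y\cdot\nabla f\,dy,\\
Y_p(\eta):=V(\eta)-pR(\eta)/r .
\end{gather*}
A \emph{$j$-profile} is a nonincreasing $4/t_j$-Lipschitz function of $N(y)$ that equals $1$ for
$N\le r-2t_j$ and $0$ for $N\ge r+t_j$. For $|s-r|\le t_j$, define
\[
\eta_{j,s}:=\int_{s-t_j}^s\chi_{\alpha K}\,\alpha^{-n-1}d\alpha\Big/\int_{s-t_j}^s\alpha^{-n-1}d\alpha .
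\]
This is a $j$-profile. It is continuous and nondecreasing in $s$, and it is within a factor $2$ of
$\min\{1,(s-N)_+/t_j\}$. By \eqref{eq:derivatives}, $R(\eta_{j,s})$ has the sign of
$A_sf(0)-A_{s-t_j}f(0)$. Set
\[
\eta_j:=\eta_{j,r-t_j},\qquad I_j:=\mu((r-t_j)K),\qquad S_j:=\{y:\,|N(y)-r|\le3t_j\}.
\]
Then $\eta_j\le\eta_{j+1}$, both are $j$-profiles, $m(\eta_j)\le I_j$, and $\eta_j\to\chi_{rK}$.

We call $j$ \emph{active} if $\sigma_j(S_j)>t_j^\kappa$. Let $j$ be active. By the third condition in the
definition of $Z_j$, we have $[r-t_j,r+t_j]\subset[1,2]$. The optimality of $r$ then gives
$R(\eta_{j,r})\ge0\ge R(\eta_{j,r+t_j})$. So for some $s\in[r,r+t_j]$, the profile $\bar\eta_j:=\eta_{j,s}$
satisfies
\[
R(\bar\eta_j)=0,\qquad m(\bar\eta_j)\ge I_j .
\]
By the first condition there is $z_j\in S_j$ with $E_j(0,z_j)\le t_j^\kappa$. Let $p_j:=\nabla N(z_j)$ and
$\Pi_j:=\Pi(0,z_j)$. The four applications of Lemma \ref{lem:rays} give
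\begin{align}
\int_{S_j}|\nabla N-p_j|\,d(\sigma_j+\sigma_{j+1})&\le t_j^\kappa,\label{eq:a}\\
\int_{S_j\cap sK}|\nabla N-p_j|\,d\mu&\le t_j^\kappa
&&\text{if }\mu(sK)\le2t_j^{-\kappa},\label{eq:b}\\
\int_{S_j\cap sK\cap\Pi_j}|\nabla N-p_j|\,d\mu&\le t_j^\kappa
&&\text{if }\mu(sK\cap\Pi_j)\le2t_j^{-\kappa},\label{eq:c}\\
\int_{S_j}\eta_{j,s}|\nabla N-p_j|\,d\mu&\le2t_j^\kappa
&&\text{if }m(\eta_{j,s})\le t_j^{-2\kappa}.\label{eq:d}
\end{align}
Here $|s-r|\le2t_j$ in \eqref{eq:b} and \eqref{eq:c}, and $|s-r|\le t_j$ in \eqref{eq:d}.

\medskip\noindent\textbf{Step 4: Two estimates for profiles.}
Suppose that $j\le j'$ and that no index strictly between them is active. Then every $j'$-profile $\eta$ satisfies
\begin{equation}\label{eq:rough}
\Big|V(\eta)-\int\eta\,G\,d\mu\Big|+\Big|R(\eta)-\int\eta\,y\cdot G\,d\mu\Big|\le Ct_j^{-\gamma}.
\end{equation}
For $j'\le j+1$ this is immediate from \eqref{eq:sigma}. Otherwise write
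\[
\eta=\eta_{j+1}+\sum_{l=j+1}^{j'-2}(\eta_{l+1}-\eta_l)+(\eta-\eta_{j'-1}).
\]
By \eqref{eq:sigma}, the differences contribute at most $C\sum_{j<l<j'}\sigma_l(S_l)\le C$.

Next, for any $l$-profiles $\eta\le\eta'$ and any $|p|\le1$, we claim that
\begin{equation}\label{eq:fine}
\begin{split}
|Y_p(\eta')-Y_p(\eta)|\le{}& C\int(\eta'-\eta)|\nabla N-p|\,d\mu+C\int_{S_l}|\nabla N-p|\,d\sigma_l\\
&+Ct_l\,m(\eta')+Ct_l^\kappa .
\end{split}
\end{equation}
Apply Lemma \ref{lem:identity} with $\psi=\eta'-\eta$. Since $\eta'$ is nonincreasing in $N$, we have
$|\Xi|\le Ct_l\eta'$. Also $\Xi$ is $C$-Lipschitz. So the term containing $\Xi$ is at most
$Ct_l\,m(\eta')+Ct_l^{1-\gamma}$. In the other term, the part coming from $G\,d\mu$ is bounded by the first
integral in \eqref{eq:fine}.

It remains to estimate $\beta(\varphi(\nabla N-p))$, where $\varphi$ is a component of $\psi y/N$.
The function $\varphi$ is bounded by $C$, is $C/t_l$-Lipschitz, and vanishes on $B(y,t_l)$ unless $y\in S_l$.
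Let $P_i$ be the mollification of $\nabla N$ at radius $t_i$. Then for $y\ne0$,
\[
\Vert P_i-\nabla N(y)\Vert_{i,y}+\Vert P_{i+1}-P_i\Vert_{i,y}\le C\omega_{2t_i}(y).
\]
Write $\nabla N-p=(P_l-p)+\sum_{i\ge l}(P_{i+1}-P_i)$. The series converges in $C^1$ near the support of
$\varphi$. Using \eqref{eq:sigma} at the scale of each term, we get
\[
|\beta(\varphi(\nabla N-p))|\le C\int_{S_l}|\nabla N-p|\,d\sigma_l+C\sum_{i\ge l}\int\omega_{2t_i}\,d\sigma_i .
\]
The last sum is at most $Ct_l^\kappa$ by the second condition in the definition of $Z_i$.
This proves \eqref{eq:fine}.

\medskip\noindent\textbf{Step 5: One active scale.}
We show that if $j$ is active and $I_j\le t_j^{-\kappa}$, then
\begin{equation}\label{eq:start}
|V(\bar\eta_j)-Y_{p_j}(\eta_j)|\le Ct_j^\kappa .
\end{equation}
Write $t,p,z,\Pi$ for $t_j,p_j,z_j,\Pi_j$. By \eqref{eq:fine}, \eqref{eq:a} and \eqref{eq:d},
\begin{equation}\label{eq:slide}
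|Y_p(\eta_{j,s})-Y_p(\eta_j)|\le Ct^\kappa\qquad\text{whenever }m(\eta_{j,s})\le t^{-2\kappa}.
\end{equation}
Since $Y_p(\bar\eta_j)=V(\bar\eta_j)$, it suffices to rule out the case $m(\bar\eta_j)>t^{-2\kappa}$.

In that case there is $s$ with $m(\eta_{j,s})=t^{-2\kappa}$. By \eqref{eq:rough},
\[
|V(\eta_{j,s})-t^{-2\kappa}e|\le\eps_0t^{-2\kappa}+Ct^{-\gamma}
\qquad\text{and}\qquad |Y_p(\eta_j)|\le Ct^{-\kappa}.
\]
By \eqref{eq:slide}, $V(\eta_{j,s})$ is within $Ct^{-\kappa}$ of a multiple of $p$. As $J_0$ is large,
$|e-cp|\le2\eps_0$ for some $c\in\R$, and necessarily $|c|\ge1/2$.
If $y\in(r+t)K\setminus\Pi$, then $p\cdot y>N(z)-1/4\ge1/2$ and $|y|\le3L$. Hence
\[
\sgn(c)\,y\cdot G(y)\ge1/4-9L\eps_0\ge1/8\qquad\text{on }(r+t)K\setminus\Pi .
\]

On the other hand, for $y\in S_j\cap\Pi$ we have
\[
(\nabla N(y)-p)\cdot y=N(y)-N(z)-p\cdot(y-z)\ge1/8,
\]
and so $|\nabla N(y)-p|\ge1/(24L)$. This implies that $\mu((r+t)K\cap\Pi)\le2t^{-\kappa}$. Indeed, otherwise
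$\mu(s'K\cap\Pi)=2t^{-\kappa}$ for some $s'\in(r-t,r+t)$. Since $I_j\le t^{-\kappa}$, at least half of this
mass lies in $S_j$, contradicting \eqref{eq:c}. Now \eqref{eq:rough} gives
\[
0=\sgn(c)R(\bar\eta_j)\ge m(\bar\eta_j)/8-Ct^{-\kappa}>0,
\]
a contradiction. Thus \eqref{eq:start} holds.

\medskip\noindent\textbf{Step 6: Consecutive active scales.}
Suppose that $j$ is active, $j'>j$, no index strictly between them is active, and $I_{j'}\le t_j^{-\kappa}$.
Sum \eqref{eq:fine} over the pairs $\eta_l\le\eta_{l+1}$, $j\le l<j'$, with $p=p_j$. The integrals
with respect to $\mu$ add up to at most $t_j^\kappa$, by \eqref{eq:b} with $s=r-t_{j'}$. The integral with respect to
$\sigma_l$ is at most $2t_l^\kappa$, by \eqref{eq:a} if $l=j$ and by inactivity if $l>j$. Therefore
\begin{equation}\label{eq:chain1}
|Y_{p_j}(\eta_{j'})-Y_{p_j}(\eta_j)|\le Ct_j^\kappa .
\end{equation}
If $j'$ is also active, we claim that
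\begin{equation}\label{eq:chain2}
|Y_{p_{j'}}(\eta_{j'})-Y_{p_j}(\eta_{j'})|\le|p_j-p_{j'}|\,|R(\eta_{j'})|\le Ct_j^\kappa .
\end{equation}

Let $W:=(r+t_{j'})K\setminus(r-2t_{j'})K$. We have $R(\eta_{j'})=R(\eta_{j'}-\bar\eta_{j'})$, and this difference
vanishes outside $W$. We can estimate it by \eqref{eq:sigma} at either of the scales $j'$ and $j'-1$.
Also $|R(\eta_{j'})|\le Ct_j^{-\kappa}$ by \eqref{eq:rough}. Together these give
\[
|R(\eta_{j'})|\le C\min\{\mu(W),t_j^{-\kappa}\}+C\min\{\sigma_{j'}(S_{j'}),\sigma_{j'-1}(S_{j'-1})\}.
\]
Choose $s\in[r-2t_{j'},r+t_{j'}]$ so that $\mu(W\cap sK)$ equals the first minimum. Then
$\mu(sK)\le2t_j^{-\kappa}$ and $W\subset S_{j'}\subset S_j$. Using \eqref{eq:b} for both $j$ and $j'$, we get
$|p_j-p_{j'}|\,\mu(W\cap sK)\le2t_j^\kappa$. If $j'>j+1$, the second minimum is at most $t_j^\kappa$, since
$j'-1$ is not active. If $j'=j+1$, then \eqref{eq:a} for both $j$ and $j'$ gives
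$|p_j-p_{j'}|\,\sigma_{j'}(S_{j'})\le2t_j^\kappa$. This proves \eqref{eq:chain2}.

\medskip\noindent\textbf{Step 7: Conclusion.}
Let $\mathcal A$ consist of $J$ and all the active indices. For $j\in\mathcal A$, let $j^+$ be the next element of
$\mathcal A$, or $\infty$ if there is none. Set $I_\infty:=\mu(rK)$. Let $j_0$ be the largest $j\in\mathcal A$ such that
either $j=J$ or $I_{j^+}>t_j^{-\kappa}$. It exists because $\mu$ is finite. Let $j_1:=j_0^+$.
We claim that for some number $m\ge I_{j_1}$,
\begin{equation}\label{eq:final}
|V-me|\le\eps_0m+Ct_{j_0}^{-\gamma}.
\end{equation}

If $j_1=\infty$, apply \eqref{eq:rough} with $j=j_0$ to $\eta_l$ and let $l\to\infty$. This gives
\eqref{eq:final} with $m=I_\infty$. If $j_1<\infty$, then $1<r<2$, and so $R(\chi_{rK})=0$. Hence
$Y_p(\eta_l)\to V$ as $l\to\infty$, uniformly for $|p|\le1$. Every active $j\ge j_1$ satisfies
$I_j\le I_{j^+}\le t_j^{-\kappa}$. So we can use \eqref{eq:start} for $j_1$, and then sum \eqref{eq:chain1} and
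\eqref{eq:chain2} over the active indices $j\ge j_1$. If there is a last one, we let $j'\to\infty$ in \eqref{eq:chain1}.
We obtain $|V-V(\bar\eta_{j_1})|\le C$. Now \eqref{eq:rough} with $j=j_0$ and $j'=j_1$ gives \eqref{eq:final}
with $m=m(\bar\eta_{j_1})$.

If $j_0>J$, then $t_{j_0}^{-\gamma}\le\sqrt m$. So in every case $|V-me|\le2\eps_0m+Ct_J^{-\gamma}$.
Thus $|V|-2e\cdot V\le-m+3|V-me|\le Ct_J^{-\gamma}$, which is \eqref{eq:goal}.
\end{proof}

\section{Summation over the scales}\label{sec:sum}

For $b>0$, let $\mathcal M_bf:=\sup_{0<r\le b}A_rf$, with no absolute value on $f$.

\begin{proposition}\label{prop:interior}
There is $C_1=C_1(n,L)\ge1$ such that for all $f\in C_c^\infty(\R^n)$, $b>0$ and measurable $W\subset\R^n$,
\[
\int_W|\nabla\mathcal M_bf|\,dx\le C\int_{W^{C_1b}}|\nabla f|\,dx .
\]
\end{proposition}

For the next two lemmas, fix $f\in C_c^\infty(\R^n)$ with $\Vert\nabla f\Vert_{L^1}=1$.
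For $k\in\Z$ and a node $a\in\cG_k:=2^{-k}\Z^n$, define
\[
\Lambda_{k,a}(y):=\prod_{i=1}^n(1-2^k|y_i-a_i|)_+,\qquad
v_k(a):=\int\Lambda_{k,a}\nabla f\,dy=m_k(a)\nu_k(a),
\]
where $m_k(a)\ge0$ and $|\nu_k(a)|=1$. We regard $m_k$ as a measure carried by $\cG_k$; its mass is at most $1$.
The functions $\Lambda_{k,a}$, $a\in\cG_k$, form a partition of unity, and
$\Lambda_{i,c}=\sum_{a\in\cG_k}\Lambda_{i,c}(a)\Lambda_{k,a}$ whenever $i\le k$. Set
\[
h_k:=\max_{2^{-k}\le r\le2^{1-k}}A_rf,\qquad O_k:=\sum_{i\ge k}|h_i-h_{i-1}|,
\]
and for $Q\in\cQ_k$, let $w(Q):=\sum_{j\ge0}2^{-\gamma j}m_{k+j}(Q^*)$.

\begin{lemma}\label{lem:cube}
For every $Q\in\cQ_k$ and every unit vector $e$,
\begin{equation}\label{eq:cube1}
\int_Q(|\nabla h_k|-2e\cdot\nabla h_k)_+\,dx
\le C\sum_{j\ge0}2^{-\gamma j}\sum_{a\in\cG_{k+j}\cap Q^*}\dist(v_{k+j}(a),\cC_e),
\end{equation}
and
\begin{equation}\label{eq:cube2}
\int_Q(|\nabla h_k|+2^kO_k)\,dx\le Cw(Q).
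\end{equation}
\end{lemma}
\begin{proof}
Both claims are invariant under scaling and homogeneous in $f$, so let $Q=[0,1]^n$. Let $0\le\psi\in\Lip_c(Q^*)$ with
$[\psi]_\gamma\le1$. Choose $c$ so large that $2^{-\gamma}(c+n)\le c-n$. Let $\psi_{-1}:=0$ and
$\psi_j:=\sum_{a\in\cG_j}(\psi(a)-ct_j^\gamma)_+\Lambda_{j,a}$ for $j\ge0$. Then
\[
(\psi-(c+n)t_j^\gamma)_+\le\psi_j\le(\psi-(c-n)t_j^\gamma)_+,
\]
so $\psi_j$ increases to $\psi$. Thus $\psi_j-\psi_{j-1}$ is a combination of the functions $\Lambda_{j,a}$,
$a\in Q^*$, with coefficients in $[0,Ct_j^\gamma]$. For every closed convex cone $\cC$ it follows that
\[
\dist\Big(\int\psi\,\nabla f\,dy,\ \cC\Big)\le C\sum_{j\ge0}t_j^\gamma\sum_{a\in\cG_j\cap Q^*}\dist(v_j(a),\cC).
\]
With $\cC=\cC_e$, Proposition \ref{prop:one} gives \eqref{eq:cube1}. Adding \eqref{eq:cube1} for $e$ and $-e$,
we get $\int_Q|\nabla h_0|\le Cw(Q)$.

With $\cC=\{0\}$, we get $|\int\psi\nabla f|\le Cw(Q)[\psi]_\gamma$ for all $\psi\in\Lip_c(Q^*)$, by splitting $\psi$ into
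its positive and negative parts. For $x\in Q$ and $r,s\in[1,4]$, \eqref{eq:derivatives} shows that $A_sf(x)-A_rf(x)$ is the integral
of $\nabla f$ against a $C$-Lipschitz field supported in $Q^*$. So $|h_0-h_{-1}|\le Cw(Q)$ on $Q$.
By scaling, $\int_P|h_i-h_{i-1}|\le C2^{-i}w(P)$ for $P\in\cQ_i$. By bounded overlap, the sum of $w(P)$ over
the cubes $P\in\cQ_i$ contained in $Q$ is at most $C2^{\gamma i}w(Q)$. Summing over $i\ge0$ gives \eqref{eq:cube2}.
\end{proof}

Next we construct vector fields that follow the direction of $\nabla f$ and are seldom updated.

\begin{lemma}\label{lem:field}
There are Lipschitz vector fields $\zeta_k$, $k\ge-1$, with $\zeta_{-1}=0$, and numbers $o(Q)\ge0$, with the
following properties. For $k\ge0$ and $Q\in\cQ_k$,
\begin{equation}\label{eq:osc}
|\zeta_k-\zeta_{k-1}|+2^{-k}|\nabla\zeta_k|\le Co(Q)\qquad\text{a.e. in }Q^*.
\end{equation}
Let $\mathcal B_j(Q)$ be the set of $a\in\cG_{k+j}\cap Q^*$ such that $|\nu_{k+j}(a)-\zeta_k(x)|>4\eps$ for
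some $x\in Q$, and let $\lambda(Q):=\sum_{j\ge0}2^{-\gamma j}m_{k+j}(\mathcal B_j(Q))$. Then
\begin{equation}\label{eq:carleson}
\sum_{k\ge0}\sum_{Q\in\cQ_k}\big(o(Q)w(Q)+\lambda(Q)\big)\le C .
\end{equation}
\end{lemma}
\begin{proof}
Let $H:=13L$ and $A:=6(2H+1)^n$. For $a\in\cG_k$, let $U_{k,a}:=a+2^{-k}[-H,H]^n$. We write $a'\sim a$ if
$a'\in\cG_k\cap U_{k,a}$.

For $l\ge0$ and $c\in\cG_i$, we have $v_i(c)=\sum_a\Lambda_{i,c}(a)v_{i+l}(a)$. Hence
\[
D_{i,l}(c):=\int\Lambda_{i,c}\,dm_{i+l}-m_i(c)=\frac12\int\Lambda_{i,c}\,|\nu_{i+l}-\nu_i(c)|^2\,dm_{i+l}.
\]
The sum over $c$ equals $m_{i+l}(\R^n)-m_i(\R^n)$, and so
\begin{equation}\label{eq:defect}
\sum_{i\in\Z}\sum_{c\in\cG_i}D_{i,l}(c)\le l .
\end{equation}
Take $l$ with $4H\le2^l<8H$. If $a'\sim a$ in $\cG_k$ and $c\in\cG_{k-l}$ is nearest to $a$, then
$\Lambda_{k-l,c}\ge4^{-n}$ at both $a$ and $a'$. Thus \eqref{eq:defect} gives
\begin{equation}\label{eq:neighbors}
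\sum_k\sum_{a\in\cG_k}\sum_{a'\sim a}\min\{m_k(a),m_k(a')\}\,|\nu_k(a)-\nu_k(a')|^2\le C .
\end{equation}

\emph{Construction.} Call $a\in\cG_k$ \emph{dominant} if $m_k(a)>0$ and $m_k(a')\le Am_k(a)$ for all $a'\sim a$.
Given $\zeta_{k-1}$, let $\cS_k$ be the set of dominant $a\in\cG_k$ with $|\zeta_{k-1}(a)-\nu_k(a)|>\eps$, and let
\[
\zeta_k:=\zeta_{k-1}+\sum_{a\in\cS_k}(\nu_k(a)-\zeta_{k-1}(a))\Lambda_{k,a}.
\]
Then $\zeta_k=\sum_a\zeta_k(a)\Lambda_{k,a}$, and by induction $|\zeta_k|\le1$. Moreover,
\[
\int(\zeta_k-\zeta_{k-1})\cdot\nabla f\,dy=\sum_{a\in\cS_k}m_k(a)\big(1-\zeta_{k-1}(a)\cdot\nu_k(a)\big)
\ge\frac{\eps^2}2m_k(\cS_k).
\]
The left-hand sides telescope, so $\sum_km_k(\cS_k)\le2/\eps^2$. For $c\in\cS_i$, we have
\[
m_{i+l}(U_{i,c})\le\sum_{c'\sim c}\int\Lambda_{i,c'}\,dm_{i+l}\le Cm_i(c)+\sum_{c'\sim c}D_{i,l}(c').
\]
Together with \eqref{eq:defect}, this gives
\begin{equation}\label{eq:packing}
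\sum_{i\ge0}\sum_{c\in\cS_i}m_{i+l}(U_{i,c})\le C(1+l)\qquad\text{for all }l\ge0 .
\end{equation}

\emph{Oscillation.} For $Q\in\cQ_k$, let
\[
o(Q):=\sum_{i=0}^k2^{i-k}\,\#\{c\in\cS_i:\,Q^*\subset U_{i,c}\}.
\]
If $i\le k$ and $\Lambda_{i,c}$ does not vanish identically on $Q^*$, then $Q^*\subset U_{i,c}$. This gives
\eqref{eq:osc}. By \eqref{eq:packing} and bounded overlap,
\begin{equation}\label{eq:ow}
\sum_{k\ge0}\sum_{Q\in\cQ_k}o(Q)\,m_{k+j}(Q^*)\le C\sum_{l\ge0}2^{-l}(1+l+j)\le C(1+j).
\end{equation}
This proves the first half of \eqref{eq:carleson}.

Similarly, suppose that $a'\sim a$ in $\cG_k$, $i\le k$ and $\Lambda_{i,c}(a)\ne\Lambda_{i,c}(a')$. Then
$a\in U_{i,c}$: for $i=k$ because $c\in\{a,a'\}$, and for $i<k$ because $1+H/2\le H$. So \eqref{eq:packing} also gives
\begin{equation}\label{eq:zeta}
\sum_{k\ge0}\sum_{a\in\cG_k}m_k(a)\max_{a'\sim a}|\zeta_k(a)-\zeta_k(a')|\le C .
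\end{equation}

\emph{Accuracy.} Let $q_k(a):=(|\zeta_k(a)-\nu_k(a)|-\eps)_+$. It vanishes at dominant nodes. If $m_k(a)>0$ and
$a$ is not dominant, choose $a'\sim a$ with $m_k(a')>Am_k(a)$. Then
\[
m_k(a)q_k(a)^2\le\frac3Am_k(a')q_k(a')^2+6m_k(a)|\zeta_k(a)-\zeta_k(a')|+3m_k(a)|\nu_k(a)-\nu_k(a')|^2 .
\]
Sum over $a$. By the choice of $A$, the first term on the right can be absorbed into the left-hand side.
Then \eqref{eq:zeta} and \eqref{eq:neighbors} give
\begin{equation}\label{eq:q}
\sum_{k\ge0}\int q_k^2\,dm_k\le C .
\end{equation}

Let $Q\in\cQ_k$ and $a\in\mathcal B_j(Q)$. By the triangle inequality and \eqref{eq:osc}, either
$q_{k+j}(a)>\eps$, or $Co(Q)>\eps$, or $\zeta_{k+j}(a)\ne\zeta_k(a)$. In the last case $a\in U_{i,c}$ for some
$c\in\cS_i$ with $k<i\le k+j$. Applying \eqref{eq:q}, \eqref{eq:ow} and \eqref{eq:packing} to the three cases, we get
\[
\sum_{k\ge0}\sum_{Q\in\cQ_k}m_{k+j}(\mathcal B_j(Q))\le C(1+j)^2 .
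\]
Multiplying by $2^{-\gamma j}$ and summing gives the second half of \eqref{eq:carleson}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:interior}]
Assume first that $\Vert\nabla f\Vert_{L^1}=1$. Fix $k_1\ge0$, let $g:=\max_{0\le k\le k_1}h_k$, and let $k(x)$ be the
least index attaining this maximum. Sums over $k$ below run from $0$ to $k_1$. Fix a unit vector $e$ and set
\[
\phi_k:=\min\{1,(6-|\zeta_k-e|/\eps)_+\},\qquad E_k:=(|\nabla h_k|-2e\cdot\nabla h_k)_+ .
\]
Note that $\phi_{-1}=0$. For $S\subset\{0,\dots,k_1\}$, define
\[
\Gamma_S:=\sum_I\Big(\max_{k\in I}h_k-h_{\min I}\Big),
\]
where $I$ runs over the maximal blocks of consecutive integers in $S$.

Adding an index $k$ to $S$ changes $\Gamma_S$ by at most $O_k$. Indeed, the term of the block starting at $k+1$,
if there is one, disappears, and it lies in $[0,O_k]$. The term of the new block containing $k$ exceeds the term of the old
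block ending at $k-1$ (or zero, if there is none) by an amount in $[0,O_k]$.

At almost every point, the gradient of a maximum of finitely many Lipschitz functions is the gradient of any function
attaining it. Since $2e\cdot\nabla h_k\ge|\nabla h_k|-E_k$, we get for a.e. $x$ that
\begin{equation}\label{eq:GammaS}
2e\cdot\nabla\Gamma_S\ge\chi_S(k(x))|\nabla g|-\sum_{k\in S}E_k-2\sum_{k\in S,\ k-1\notin S}|\nabla h_k| .
\end{equation}
Let $c_S(x)$ be the measure of the set of $t\in(0,1)$ for which $\{k\le k_1:\,\phi_k(x)>t\}=S$. These functions are Lipschitz, and
\[
\sum_{S\ni k}c_S=\phi_k,\qquad \sum_{S\ni k,\ S\not\ni k-1}c_S=(\phi_k-\phi_{k-1})_+ .
\]
By the previous paragraph,
\[
\Big|\sum_S(c_S(x')-c_S(x))\Gamma_S(x)\Big|\le\sum_kO_k(x)|\phi_k(x')-\phi_k(x)|,
\]
and so $|\sum_S\Gamma_S\nabla c_S|\le\sum_kO_k|\nabla\phi_k|$ a.e. The function $\sum_Sc_S\Gamma_S$ is Lipschitz with
compact support, so its gradient has integral zero. By the Leibniz rule and \eqref{eq:GammaS},
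\[
\int\phi_{k(x)}(x)|\nabla g|\,dx\le\sum_k\int\big(\phi_kE_k+2|\phi_k-\phi_{k-1}||\nabla h_k|+2O_k|\nabla\phi_k|\big)\,dx .
\]

Consider $Q\in\cQ_k$. By \eqref{eq:osc} and \eqref{eq:cube2}, the integral of the last two terms over $Q$ is at most
$Co(Q)w(Q)$. If $\phi_k$ is nonzero somewhere in $Q$, then every node $a\in\cG_{k+j}\cap Q^*$ outside $\mathcal B_j(Q)$ has
$|\nu_{k+j}(a)-e|\le10\eps$, and so $v_{k+j}(a)\in\cC_e$. Thus $\int_Q\phi_kE_k\le C\lambda(Q)$ by \eqref{eq:cube1}.
From \eqref{eq:carleson} we conclude that
\[
\int\phi_{k(x)}(x)|\nabla g|\,dx\le C .
\]

Sum this over a finite $\eps$-net of unit vectors $e$. This bounds the integral of $|\nabla g|$ over the set where
$\zeta_{k(x)}(x)$ is within $4\eps$ of the unit sphere. If $Q\in\cQ_k$ contains a point at which $\zeta_k$ is farther from the
sphere, then $\lambda(Q)=w(Q)$, and so $\int_Q|\nabla h_k|\le C\lambda(Q)$. Hence $\int|\nabla g|\le C$.
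Letting $k_1\to\infty$ and rescaling, we get
\[
\Vert\nabla\mathcal M_bf\Vert_{L^1(\R^n)}\le C\Vert\nabla f\Vert_{L^1(\R^n)}
\qquad\text{for all }f\in C_c^\infty(\R^n),\ b>0 .
\]

To localize, let $Q$ be a cube of side $b$ and let $c$ be the mean of $f$ on $Q^*$. Take $\vartheta\in C_c^\infty(Q^*)$ with
$0\le\vartheta\le1$, $\vartheta=1$ on $Q^{Lb}$, and $|\nabla\vartheta|\le C/b$. Then
$\mathcal M_bf=c+\mathcal M_b(\vartheta(f-c))$ on $Q$. The Leibniz rule and the Poincar\'e inequality give
$\int_Q|\nabla\mathcal M_bf|\le C\int_{Q^*}|\nabla f|$. Sum over the cubes of a grid that meet $W$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to treat balls whose radius is comparable to $d(x)$. A point near $\partial\Om$ may belong to such
balls at arbitrarily many scales, so we again need a gain from convexity.

\begin{proposition}\label{prop:domain}
Let $\Om$ be bounded and open, let $f\in C_c^\infty(\R^n)$, and let $g(x):=\sup_{0<r\le d(x)}A_rf(x)$. Then
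\begin{equation}\label{eq:domain1}
\int_\Om|\nabla g|\,dx\le C\int_\Om|\nabla f|\,dx .
\end{equation}
If $W\subset\Om$ is open and $\dist(W,\partial\Om)>Lb$, then also
\begin{equation}\label{eq:domain2}
\int_W|\nabla g|\,dx\le C\int_{W^{C_1b}}|\nabla f|\,dx+C|W|b^{-n}\int_\Om|\nabla f|\,dx .
\end{equation}
\end{proposition}
\begin{proof}
The function $d$ is $1$-Lipschitz. The function $g$ is Lipschitz, being the supremum of the uniformly Lipschitz functions
$x\mapsto A_{\alpha d(x)}f(x)$, $0<\alpha\le1$. Since $d(x-\xi)\le d(x)+N(\xi)$, we have
$p(x):=-\nabla d(x)\in K^\circ$ a.e.

Suppose that $g$ and $d$ are differentiable at $x$, and that $d(x)>b$ and $g(x)>\mathcal M_bf(x)$. Then $g(x)=A_rf(x)$
for some $r\in(b,d(x)]$. The function $x'\mapsto A_{r+d(x')-d(x)}f(x')$ touches $g$ from below at $x$. By \eqref{eq:derivatives},
\begin{equation}\label{eq:gradg}
\nabla g(x)=\frac1{|rK|}\int_{x+rK}\Big(\nabla f-\frac{p(x)}r\,(y-x)\cdot\nabla f\Big)dy .
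\end{equation}
In particular $|\nabla g(x)|\le Cb^{-n}\int_\Om|\nabla f|$. On the set where $g=\mathcal M_bf$, the gradients of these functions agree a.e.
So \eqref{eq:domain2} follows from Proposition \ref{prop:interior}.

To prove \eqref{eq:domain1}, divide $\Om$ into the layers $\{2C_1b\le d<4C_1b\}$, $b\in2^{\Z}$. Their
$C_1b$-neighborhoods lie in $\Om$ and have bounded overlap. Thus Proposition \ref{prop:interior} takes care of the part
of each layer where $g=\mathcal M_bf$. Let $W_b$ be the rest of the layer, and let $x\in W_b$ satisfy \eqref{eq:gradg}.
Apply Lemma \ref{lem:identity}, centered at $x$, with $\Psi=\chi_{[r/2,r)}$. On $x+rK$ we have
\[
|\Xi|\le C(r-N(y-x))/r\le Cd(y)/b,
\]
and on $x+(r/2)K$ we have $d(y)/b\ge1/2$. Therefore
\begin{equation}\label{eq:kernel}
|\nabla g(x)|\le Cb^{-n}\int_{x+d(x)K}\Big(|\nabla N(y-x)-p(x)|+\frac{d(y)}b\Big)|\nabla f(y)|\,dy .
\end{equation}

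Fix $y\in\Om$ and let $P:=\{x\in W_b:\,N(y-x)<d(x)\}$. Then $P\subset B(y,Cb)$, and $P$ is empty unless $d(y)\le Cb$.
Along a ray $x=y-s\theta$, the function $d(x)-s$ is nonincreasing. It starts from $d(y)$ and is positive on $P$.
For a.e. ray, its derivative is $p(x)\cdot\theta-1$ a.e. Thus in polar coordinates we get
\[
\int_P\big(N(y-x)-p(x)\cdot(y-x)\big)\,dx\le Cb^nd(y).
\]
Lemma \ref{lem:convex} with $\delta=\sqrt{b\,d(y)}$ now gives
\[
\int_P|\nabla N(y-x)-p(x)|\,dx\le Cb^n\sqrt{d(y)/b}.
\]
By \eqref{eq:kernel} and Fubini's theorem,
\[
\sum_b\int_{W_b}|\nabla g|\,dx\le C\int_\Om|\nabla f(y)|\sum_{b\ge d(y)/C}\sqrt{d(y)/b}\;dy\le C\int_\Om|\nabla f|\,dy .\qedhere
\]
\end{proof}

We can now prove the general form of our result. By the remarks at the beginning of Section \ref{sec:prelim},
Theorem \ref{thm:intro} follows from it with $L=n$.

\begin{theorem}\label{thm:main}
Let $K$ be any open convex set satisfying \eqref{eq:K}. Let $\Om\subset\R^n$ be open and let $u\in L^1_{\loc}(\Om)$ with
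$\Vert Du\Vert(\Om)<\infty$. Then $M_\Om u\in L^1_{\loc}(\Om)$, and with $C=C(n,L)$,
\[
\Vert DM_\Om u\Vert(\Om)\le C\Vert Du\Vert(\Om)\qquad\text{and}\qquad\Vert DM_\Om u\Vert^s\le C\Vert Du\Vert^s .
\]
\end{theorem}
\begin{proof}
First we remove the smoothness assumption on $N$. Choose convex sets $K_i$ with smooth boundary and
$K\subset K_i\subset(1+1/i)K$. They satisfy \eqref{eq:K} with $2L$ in place of $L$, and the corresponding functions $g$ of
Proposition \ref{prop:domain} converge uniformly. By lower semicontinuity, that proposition holds for $K$, with $L$ replaced by $2L$.

Since $\Vert D|u|\Vert\le\Vert Du\Vert$, we can assume that $u\ge0$. By \eqref{eq:derivatives} and mollification,
$|\partial_rA_ru(x)|\le Cr^{-n}\Vert Du\Vert(\Om)$ for $r<d(x)$. So $M_\Om u$ is finite at the Lebesgue points of $u$, except possibly
when $n=1$ and $\Om=\R$. In that case $u$ is bounded. Hence $M_\Om u$ is always finite a.e.

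Let $\Om'\Subset\Om$ be open. Take nonnegative $f_i\in C_c^\infty(\R^n)$ that agree on $\Om'$ with mollifications of $u$ at radii
tending to zero. Then $f_i\to u$ in $L^1(\Om')$ and $\int_{\Om'}|\nabla f_i|\le\Vert Du\Vert(\Om)$. By the weak type $(1,1)$ inequality,
a subsequence of $M_{\Om'}f_i$ converges to $M_{\Om'}u$ a.e. By \eqref{eq:domain1} and Proposition \ref{prop:lsc},
\[
\Vert DM_{\Om'}u\Vert(\Om')\le C\Vert Du\Vert(\Om).
\]
As $\Om'$ increases to $\Om$, the functions $M_{\Om'}u$ increase to $M_\Om u$. Applying Proposition \ref{prop:lsc} again, on each
relatively compact open subset of $\Om$, we get the local integrability and the first inequality.

Taking the same limits in \eqref{eq:domain2}, we obtain
\[
\Vert DM_\Om u\Vert(W)\le C\Vert Du\Vert(W^{2C_1b})+C|W|b^{-n}\Vert Du\Vert(\Om)
\]
whenever $W$ is open and $W^{2(C_1+L)b}\Subset\Om$. Let $F\subset\Om$ be compact with $|F|=0$. Let $W$ decrease to $F$, and then let
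$b\to0$. This gives $\Vert DM_\Om u\Vert(F)\le C\Vert Du\Vert(F)$. The second inequality follows by inner regularity.
\end{proof}

\begin{example}\label{ex:nonconvex}
Convexity cannot be dropped, even for small perturbations of a square. Fix $0<\alpha\le1/100$ and consider the star-shaped set
\[
K:=\{y\in\R^2:\,|y_1|<1,\ -1<y_2<1+\phi(y_1)\},\qquad\phi(\theta):=-\int_0^\theta w,
\]
where $\alpha\le w\le5\alpha$ is defined as follows. For $k\ge1$ let $I:=(2^{-k-1},2^{-k})$ and $m:=4^k$. Take a large even integer $A$,
depending on $k$ and $\alpha$. For $0\le j\le m$ set $\ell_j:=|I|A^{-j}$ and
\[
P_j(\theta):=\prod_{l=1}^j\big(1+\mathrm i\,m^{-1/2}(-1)^{\lfloor\theta/\ell_l\rfloor}\big),\qquad
w_j:=\alpha(3+\operatorname{Im}P_j).
\]
Then $|P_j|\le2$, and $P_j$ has mean $1$ on $I$. Let $w:=w_m$ on $I$, and $w:=3\alpha$ outside all of these intervals.
On $I$, the function $w_j$ is constant on the intervals of the grid $\ell_j\Z$. For $j<m$, the function $w-w_j$ has mean zero on the
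intervals of the grid $2\ell_{j+1}\Z$.

Let $\Phi(y):=(1-|y_1|)_+\min\{1,(2-|y_2|)_+\}$ and $u:=1+\partial_1\Phi$. Then $u\ge0$ and $\Vert Du\Vert(\R^2)<\infty$.
Let $\theta\in I$ be the midpoint of an interval of the grid $\ell_j\Z$, $j\ge1$. Let $10/\ell_j\le T\le20/\ell_j$ and
$x:=-T(\theta,1+\phi(\theta))$. The boundary of $x+rK$ meets the support of $\Phi$ only if $|r-T|\le3$, and then only along its upper side.
For such $r$, the divergence theorem gives
\[
0\le\int_{x+rK}\partial_1\Phi\,dy\le\int_{-1}^1(1-|s|)\,w\Big(\frac{s+T\theta}r\Big)ds,
\]
with equality on the right if $r=T$. The argument of $w$ is within $3/T<\ell_j/2$ of $\theta$. Hence
\[
|K|T^2\big(M_{\R^2}u(x)-1\big)=w_j(\theta)+O(1/A).
\]

The values of $w_j$ on the two halves of an interval of the grid $2\ell_j\Z$ differ by $2\alpha m^{-1/2}|\operatorname{Re}P_{j-1}|$.
So for large $A$ and fixed $T$, the variation of $M_{\R^2}u$ along the curve $\theta\in I$ is at least
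$c\alpha m^{-1/2}T^{-2}|I|/\ell_j$, with an absolute constant $c>0$. In this region $M_{\R^2}u$ is locally Lipschitz. Integrate in $T$ by the
coarea formula, and sum over $j=1,\dots,m$. We find that the variation in the sector over $I$ is at least a constant times
$\alpha m^{1/2}|I|=\alpha/2$. Summing over $k$ gives $\Vert DM_{\R^2}u\Vert(\R^2)=\infty$.
\end{example}

\begin{example}\label{ex:PI}
Unlike the Leibniz rule, Theorem \ref{thm:intro} does not extend to all doubling spaces that support a Poincar\'e inequality.
This is in the spirit of Buckley's example \cite{Bu} of a Lipschitz function with a discontinuous maximal function. Let
\[
\phi(y):=10\max\{-y,0\}+10\sum_{k\in\Z}\big(10^k-100|y-10^k|\big)_+ .
\]
Equip $X=\R$ with Lebesgue measure and the metric $|x-y|+|\phi(x)-\phi(y)|$. Since $\phi$ is Lipschitz, $X$ is bi-Lipschitz equivalent
to the Euclidean line. Thus it is complete and doubling and supports a $(1,1)$-Poincar\'e inequality. Let $u:=\chi_{(-\infty,0)}$.

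The ball with center $1$ and radius $3$ contains $(-12/11,-10/11)$, and it meets $(0,\infty)$ in a set of measure at most $1/50$.
So $M_Xu>1/2$ near $1$. A ball with center $x\in[2,9]$ and radius $r$ meets $(-\infty,0)$ only if $r>x$, and then in a set of measure
at most $r/11$. It also contains $(x,x+r)\cap\{\phi=0\}$, which then has measure at least $19r/20$. So $M_Xu\le1/10$ on $[2,9]$.
Since $M_Xu(10x)=M_Xu(x)$, the maximal function has infinite variation in every neighborhood of the origin.
\end{example}

\end{document}
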